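# Critical well-posedness for Davey–Stewartson systems with hyperbolic mean flow, and large-data scattering for DS-I

Claude

*Autonomous unpublished manuscript*

**Abstract.** The elliptic–hyperbolic Davey–Stewartson system is $L^2$-critical, but its nonlinearity loses a derivative. We prove local well-posedness for arbitrary data in $L^2(\mathbb R^2)$, with an analytic flow, and scattering for small data. The same holds for the hyperbolic–hyperbolic system, except at one parameter value where the cubic estimate is false. For the integrable DS-I equation with radiation boundary conditions, every $L^2$ solution is global and scatters.

## 1. Introduction

Consider, on $\mathbb R^2$,
$$
i\partial_tu+\delta\partial_1^2u+\partial_2^2u=c_1|u|^2u+c_2u\,\partial_1\psi,\qquad (\partial_1^2-c^2\partial_2^2)\psi=\partial_1|u|^2, \tag{DS}
$$
with $\delta\in\mathbb R\setminus\{0\}$, $c>0$ and $c_1,c_2\in\mathbb C$. The elliptic–hyperbolic case $\delta>0$ describes water-wave packets with strong surface tension. The case $\delta<0$ is called hyperbolic–hyperbolic. We solve the second equation by
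$$
\psi=\tfrac12(I_++I_-)|u|^2,\qquad I_\pm\rho(z)=\int(1_{s>0}-\theta_\pm)\,\rho\big(z-s(1,\pm c)\big)\,ds .
$$
The choices $\theta_\pm\in\{0,1\}$ give the usual radiation conditions, and $\theta_\pm=\frac12$ gives the symmetric one. The integrable case, in characteristic coordinates and with radiation conditions, is
$$
i\partial_tu+\Delta u+2\sigma u\Big(\int_{-\infty}^y\partial_x|u|^2\,dy'+\int_{-\infty}^x\partial_y|u|^2\,dx'\Big)=0,\qquad\sigma=\pm1. \tag{DS-I}
$$

### Previous results

When the equation for $\psi$ is elliptic, Ghidaglia and Saut [GS] proved local well-posedness in the scaling-critical space $L^2$. In the elliptic–hyperbolic case they obtained only small weak solutions, without uniqueness. To my knowledge, the best later results are the following.

* Linares–Ponce [LP] and Hayashi [H1] proved local well-posedness for small data in weighted Sobolev spaces, including hyperbolic–hyperbolic systems.
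* In the elliptic–hyperbolic case, Chihara [C] and Hayashi–Hirata [HH2] removed the weights when the mass is small, the latter at regularity $H^{5/2}$. Hayashi [H2] treated large data in $H^s\cap\langle z\rangle^{-s}L^2$, $s>1$.
* Global existence and scattering are known for small, smooth, localized data [C, HH1].
* DS-I can be solved by inverse scattering. See Nizhnik–Pochinaiko [NP], based on Nizhnik's theory of the hyperbolic Dirac system with square-integrable potentials, and Fokas–Sung [FS] for Schwartz data.

Large-data scattering in $L^2$ is known for defocusing DS-II, whose mean flow is elliptic [NRT]. For one-dimensional nonlocal derivative NLS equations, Hadama [Ha] recently obtained a small-data $L^2$ theory.

### Results

Let $L$ be a real, nondegenerate, homogeneous second-order operator with constant coefficients on $\mathbb R^2$, and let $U(t)=e^{itL}$. A *frame* is an area-preserving linear coordinate system $(x,y)$ in which $L=a\partial_x^2+a'\partial_y^2$. Fix a finite set $\mathcal E$ of frames with distinct $y$-axes. We study
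$$
i\partial_tu+Lu=\Phi(|u|^2)u,\qquad \Phi\rho=c_0\rho+\sum_{e\in\mathcal E}\partial_x\int\kappa_e(y-y')\rho(x,y')\,dy', \tag{1}
$$
where $c_0\in\mathbb C$, $\kappa_e\in L^\infty(\mathbb R)$, and each summand is written in its own frame.

This includes (DS) whenever $\delta c^2\ne-1$. Indeed, put $D_\pm=\partial_1\pm c\partial_2$ and $D'_\pm=\partial_2\mp\delta c\partial_1$. Then
$$
(1+\delta c^2)(\delta\partial_1^2+\partial_2^2)=D_\pm'^2+\delta D_\pm^2,\qquad (1+\delta c^2)\partial_1I_\pm=1\mp cD'_\pm I_\pm .
$$
So we take the two frames with $\partial_x\parallel D'_\pm$ and $\partial_y\parallel D_\pm$.

In a frame, we view $f\in L^2(\mathbb R^2)$ as a map $x\mapsto f(x)\in H:=L^2_y$. For a Banach-valued function $g$ on $\mathbb R$, put
$$[g]^2=\iint\|g(x+h)-g(x)\|^2\,\frac{dx\,dh}{h^2}.$$
Let $b_e(f,g)$ be this seminorm of $x\mapsto f(x,y)\overline{g(x,y')}\in L^2_{y,y'}$ in the frame $e$. Set
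$$
b(f,g)=\|f\bar g\|_2+\sum_e b_e(f,g),\qquad B_I(u,v)=\|b(u(t),v(t))\|_{L^2_t(I)}.
$$
In Section 3 we define a Banach space $X(I)\subset C(I;L^2)\cap L^4(I\times\mathbb R^2)$. Smooth functions are dense in it, and the nonlinearity extends continuously from them to a map from $X(I)$ into distributions. A *solution* is a function that belongs to $X$ on compact time intervals and satisfies Duhamel's formula.

**Theorem 1.** *The following hold for (1), and hence for (DS) with $\delta c^2\neq-1$.*

1. *Every $u_0\in L^2$ has a unique maximal solution $u$, defined on an open interval $(T_-,T_+)\ni0$. For each compact subinterval $I\ni0$, the solution map is real analytic from an $L^2$-neighbourhood of $u_0$ to $X(I)$.*
2. *If $B_{[0,T_+)}(u,u)<\infty$, then $T_+=\infty$ and $u$ scatters: $U(-t)u(t)$ converges in $L^2$ as $t\to\infty$. The same holds backward in time.*
3. *If $\|u_0\|_2$ is small, then $u$ is global and scatters in both directions.*
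4. *If $u_0\in H^k$, $k\in\mathbb N$, then $u\in C((T_-,T_+);H^k)$, with continuous dependence. Every distributional solution in $L^\infty_tH^1$ with datum $u_0$ coincides with $u$.*

**Theorem 2.** *For either sign $\sigma$ and every $u_0\in L^2$, the solution of (DS-I) is global and scatters in both directions. Moreover,*
$$\|u\|_{L^4(\mathbb R^3)}^2\le B_{\mathbb R}(u,u)\le C(\|u_0\|_2).$$

Theorem 1 removes the regularity, decay and smallness assumptions from the local theory, and the regularity and decay assumptions from the small-data global theory. The transform used in Theorem 2 is classical. What is new there is the space-time bound and scattering, for unique strong solutions with arbitrary $L^2$ data.

The value $\delta c^2=-1$ must be excluded from an analytic theory when $c_2\ne0$. In characteristic coordinates, $L$ is then a multiple of $\partial_x\partial_y$. The dilation $(x,y)\mapsto(\lambda x,y/\lambda)$ preserves $L$ and the $L^2$ norm, but multiplies the two nonlocal terms by $\lambda^{\pm2}$. So the cubic Picard iterate is unbounded on $L^2$.

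### Method

Our method resembles the one that Colliander, Kenig and Staffilani [CKS] used for KP-I. They recover a lost derivative from two directional smoothing estimates, in $L^\infty_xL^2_{t,y}$ and $L^\infty_yL^2_{t,x}$. Each is paired with a maximal estimate for the other factor, and the argument closes by contraction. The price is weights, regularity and smallness.

We also work in two directions, but in each we use the single scale-invariant quantity $b_e$. For free waves, its bound is a vector-valued form of the Ozawa–Tsutsumi estimate [OT] (see also [PV]), which also underlies [Ha]. To handle forced waves we observe that, in the dual estimate, a cutoff in time is exactly a cutoff to a half-plane in space. We remove smallness by showing that the linearized Duhamel operator behaves like a Volterra operator for short times.

## 2. A pairing inequality

**Lemma 3.** *Let $\mathfrak q$ be a bounded real-bilinear form on a Banach space $E$. For $g\in H^1(\mathbb R;E)$ and $\tilde g\in L^2(\mathbb R;E)$,*
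$$\Big|\int\mathfrak q(\partial_xg,\tilde g)\,dx\Big|\lesssim\|\mathfrak q\|\,[g]\,[\tilde g].$$

*Proof.* Let $\tau_h$ be translation by $h$, let $A_h=(\tau_h-\tau_{-h})/2h$, and put $\omega(h)=\int\mathfrak q(A_hg,\tilde g)dx$. Then $\omega(0+)$ is the integral in question and $\omega(\infty)=0$. Hence
$$\omega(0+)\log2=\int_0^\infty(\omega(h)-\omega(2h))\frac{dh}h.$$
Since $A_h-A_{2h}=(4h)^{-1}(\tau_h-\tau_{-h})(\tau_{-h}-1)(\tau_h-1)$, we have
$$|\omega(h)-\omega(2h)|\le (2h)^{-1}\|\mathfrak q\|\,\|(\tau_h-1)g\|_{L^2}\|(\tau_h-1)\tilde g\|_{L^2}.$$
Apply Cauchy–Schwarz. ∎

The kernel $k(y,y')=f(x+h,y)\bar g(x+h,y')-f(x,y)\bar g(x,y')$ has rank at most two. Therefore
$$\int|k(y,y)|\,dy\le\|k\|_{\rm trace}\le\sqrt2\,\|k\|_{HS}.$$
Thus the $L^1_y$-valued function $f\bar g$ satisfies $[f\bar g]\le\sqrt2\,b_e(f,g)$. Lemma 3 with $E=L^1_y$ now gives
$$
|\langle\Phi(f_1\bar f_2)f_3,f_4\rangle|\lesssim b(f_1,f_2)\,b(f_3,f_4),\qquad f_j\in H^1(\mathbb R^2). \tag{2}
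$$

## 3. The space $X$ and the trilinear estimate

Let $I$ be a compact interval. All constants in this section are independent of $I$. Put $\mathcal L=i\partial_t+L$, $\mathcal D=C^\infty(I;\mathcal S(\mathbb R^2))$, and
$$
\|f\|_S=\|f\|_{L^\infty_tL^2}+\|f\|_{L^4_{t,z}}+\sum_e\|f\|_{L^8_tL^4_xL^2_y}.
$$
We use the Strichartz estimates in $L^8_tL^4_x$ in one dimension, and in $L^4_{t,z}$ in two dimensions for either signature [GS]. By Minkowski's inequality they hold for Hilbert-valued functions. Since $e^{ita'\partial_y^2}$ is unitary on $H$, they give $\|U(t)\phi\|_S\lesssim\|\phi\|_2$.

Let $\mathcal T\subset\mathcal D$ consist of the following test functions.

* The free waves $U(t)\phi$ with $\phi\in\mathcal S$ and $\|\phi\|_2\le1$.
* The functions
$$
w(t,z)=\int_{\ell(z')<\ell(z)}\Gamma(t,z,z')f(t,z')\,dz'. \tag{3}
$$
Here $\ell=\pm x$ in one of the frames, and $f\in\mathcal D$ has $\|f\|_S\le1$. The kernel is that of $\Gamma(t)=U(t)\Gamma_0U(-t)$, where $\Gamma_0$ has a Schwartz kernel and $\|\Gamma_0\|_{HS}\le1$.

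Every $w\in\mathcal T$ satisfies $\|w(t)\|_2\le1$. Define $X(I)$ as the completion of $\mathcal D$ under
$$
\|u\|_X=\|u\|_{L^\infty_tL^2}+\sup_{w\in\mathcal T}\int_I|\langle\mathcal Lu,w\rangle|\,dt .
$$
We record four elementary properties.

* $X(I)$ embeds in $C(I;L^2)$. Indeed, suppose $u_n$ is Cauchy in $X$ and tends to zero in $C(I;L^2)$. Each $\langle\mathcal Lu_n,w\rangle$ converges in $L^1(I)$, and its distributional limit is zero. The Cauchy property then gives $\|u_n\|_X\to0$.
* By density, $X(I)$ contains every $u\in C(I;L^2)$ with $\mathcal Lu\in L^1_tL^2$, and $\|u\|_X\le\|u(t_0)\|_2+2\|\mathcal Lu\|_{L^1L^2}$ for $t_0\in I$.
* Restriction to a subinterval does not increase the norm, as one sees by multiplying $f$ in (3) by time cutoffs. The norm is subadditive over adjacent intervals. Hence elements with matching endpoint values can be glued, by gluing approximants.
* $\|u\|_{X(I')}\to\|u(t_0)\|_2$ as $I'$ shrinks to $t_0$. This is clear on $\mathcal D$ and follows on $X$ by density.

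**Lemma 4.** $\|u\|_S\lesssim\|u\|_X$.

*Proof.* Let $p(t)=U(-t)u(t)$. Testing against free waves gives
$$\Big\|\sum_j\pm\big(p(t_{j+1})-p(t_j)\big)\Big\|_2\le\|u\|_X$$
for every partition and every choice of signs. Averaging the square over the signs bounds the 2-variation of $p$ by $\|u\|_X$.

For $q>2$, the embedding $V^2\subset U^q$ [HHK, §2] writes $p=\sum\lambda_np_n$ with $\sum|\lambda_n|\lesssim\|u\|_X$. Each $p_n$ is a step function $\sum_k1_{I_k}\phi_k$ with $\sum_k\|\phi_k\|_2^q\le1$. Apply the Strichartz estimates on each step, with $q=4$ and $q=8$. ∎

**Lemma 5.** $B_I(u,v)\lesssim\|u\|_X\|v\|_X$.

*Proof.* By density and Fatou's lemma, assume $u,v\in\mathcal D$. Lemma 4 controls $\|u\bar v\|_{L^2_{t,z}}$.

Fix a frame. Let $M(t)$ be multiplication by $g(t,x)=\int e^{ikx}\hat g(t,k)\,dk$, where $\hat g(t,k)$ is an operator on $H$ whose kernel is $C_c^\infty$ in $(t,k,y,y')$. By Plancherel and duality, it suffices to prove
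$$
\Big|\int_I\langle Mu,v\rangle dt\Big|\lesssim\|g\|_*\|u\|_X\|v\|_X,\qquad \|g\|_*^2=\iint\|\hat g(t,k)\|_{HS}^2\frac{dt\,dk}{|k|}, \tag{4}
$$
when $\hat g$ is supported in $ak>0$ or in $ak<0$. We treat the first case. The second only reverses the half-planes below.

Define
$$
K(t)=\int_0^\infty U(\tau)M(t-\tau)U(-\tau)\,d\tau,\qquad\Gamma(t)=\int_{\mathbb R}U(\tau)M(t-\tau)U(-\tau)\,d\tau .
$$
Then $\Gamma(t)=U(t)\Gamma(0)U(-t)$. With $V(\tau)=e^{i\tau a'\partial_y^2}$,
$$
U(\tau)M(s)U(-\tau)f(x)=\int e^{ikx-iak^2\tau}\,V(\tau)\hat g(s,k)V(-\tau)f(x-2ak\tau)\,dk .
$$
Substitute $x'=x-2ak\tau$. The operator-valued kernel of $\Gamma(t)$ is then
$$
\Gamma(t,x,x')=\int e^{ik(x+x')/2}\,V(\tau)\hat g(t-\tau,k)V(-\tau)\Big|_{\tau=\frac{x-x'}{2ak}}\frac{dk}{2|ak|}.
$$
This is a Schwartz kernel, and Plancherel in $(x+x')/2$ gives $\|\Gamma\|_{HS}^2=\pi|a|^{-1}\|g\|_*^2$.

Since $ak>0$, the condition $\tau>0$ is equivalent to $x'<x$. So **the kernel of $K(t)$ is $1_{x'<x}\Gamma(t,x,x')$**. Consequently $Ku$ and $K^*v$ are multiples of test functions (3), with factors $\|\Gamma\|_{HS}\|u\|_S$ and $\|\Gamma\|_{HS}\|v\|_S$. Finally,
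$$
\frac d{dt}\langle Ku,v\rangle=\langle Mu,v\rangle-i\langle\mathcal Lu,K^*v\rangle+i\langle Ku,\mathcal Lv\rangle .
$$
Integrate over $I$. The bound $\|K(t)\|\le\|\Gamma\|_{HS}$, the definition of $X$, and Lemma 4 give (4). ∎

The argument closes because the test functions satisfy the same estimate, in every frame.

**Lemma 6.** *For $w\in\mathcal T$, $B_I(w,v)\lesssim\|v\|_X$.*

*Proof.* Free waves are covered by Lemma 5. Let $w$ be as in (3), and assume $v\in\mathcal D$. Choose an orthonormal basis $(e_n)$ of Schwartz functions and put $\phi_n=\Gamma_0e_n$. Then
$$
\Gamma(t,z,z')=\sum_nU(t)\phi_n(z)\,\overline{U(t)e_n(z')},\qquad\sum_n\|\phi_n\|_2^2\le1 .
$$
In particular $|w|^2\le\sum_n|U\phi_n|^2$, so $\|w\bar v\|_{L^2_{t,z}}\lesssim\|v\|_X$.

Now fix any frame $(x,y)$, and write $\ell=\alpha x+\alpha'y$. Suppress $t$ and set $m(r)=1_{\{\ell<r\}}f$. With $\ell=\ell(x,y)$, the increment
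$$w(x+h,y)\bar v(x+h,y')-w(x,y)\bar v(x,y')$$
equals $J_1+J_2$, where
$$
\begin{aligned}
J_1&=\int\big(\Gamma(x+h,y;z')\bar v(x+h,y')-\Gamma(x,y;z')\bar v(x,y')\big)\,m(\ell+\alpha h)(z')\,dz',\\
J_2&=\bar v(x,y')\int\Gamma(x,y;z')\big(m(\ell+\alpha h)-m(\ell)\big)(z')\,dz'.
\end{aligned}
$$
We estimate both in $L^2(h^{-2}dh\,dt\,dx\,dy\,dy')$.

Since $\|m(r)\|_2\le1$, Cauchy–Schwarz and Parseval in $z'$, followed by Lemma 5, give
$$\|J_1\|^2\le\sum_nB_I(U\phi_n,v)^2\lesssim\|v\|_X^2.$$

For $J_2$, write $z'=(s,r)$ in the frame that defines $\ell$, with $s=\ell(z')$. Then
$$
|J_2|\le|v(x,y')|\,\Big|\int_\ell^{\ell+\alpha h}\|\Gamma(x,y;s,\cdot)\|_{L^2_r}\|f(s,\cdot)\|_{L^2_r}\,ds\Big|.
$$
Hardy's inequality states that $\int h^{-2}|\int_\ell^{\ell+\alpha h}G|^2dh\le4|\alpha|\int|G|^2$. Together with Hölder's inequality it yields
$$
\begin{aligned}
\|J_2\|^2&\lesssim\iiint\|v(t,x)\|_{L^2_y}^2\,\|\Gamma(t,x,s)\|_{L^2_{y,r}}^2\,\|f(t,s)\|_{L^2_r}^2\,dx\,ds\,dt\\
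&\le\|v\|_{L^8_tL^4_xL^2_y}^2\,\|\Gamma\|_{L^4_{t,x,s}L^2_{y,r}}^2\,\|f\|_{L^8_tL^4_sL^2_r}^2 .
\end{aligned}
$$
The kernel solves $i\partial_t\Gamma+(L_z-L_{z'})\Gamma=0$. After removing the unitary evolution in $(y,r)$, this is a Hilbert-valued nondegenerate Schrödinger equation in $(x,s)\in\mathbb R^2$. The $L^4$ Strichartz estimate bounds the middle factor by a constant, and Lemma 4 finishes the proof. ∎

For $0\in I$, put
$$\mathcal GF=-i\int_0^tU(t-s)F(s)\,ds,\qquad\mathcal N(u_1,u_2,u_3)=\mathcal G\big(\Phi(u_1\bar u_2)u_3\big).$$
Since $\mathcal T$ contains the free waves, $\|\mathcal GF\|_X\le2\sup_{w\in\mathcal T}\int_I|\langle F,w\rangle|dt$. So (2) and Lemmas 5 and 6 give, for $u_j\in\mathcal D$,
$$
\|\mathcal N(u_1,u_2,u_3)\|_X\lesssim B_I(u_1,u_2)\|u_3\|_X\lesssim\prod_{j=1}^3\|u_j\|_X. \tag{5}
$$
Thus $\mathcal N$ extends to $X^3$ with the same bounds. By (2) and Lemma 5, the nonlinearity itself extends continuously as a distribution. Duhamel's formula for (1) reads
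$$u=U(t)u_0+\mathcal N(u,u,u).$$

## 4. Linearization at a large profile

Estimate (5) alone does not handle large data, because the linearization of $\mathcal N$ need not be small on short intervals. Let $\varphi\in C_c^\infty(\mathbb R^2)$, regarded as constant in time. Define the real-linear operator
$$Rw=\mathcal N(w,\varphi,\varphi)+\mathcal N(\varphi,w,\varphi)+\mathcal N(\varphi,\varphi,w).$$

**Proposition 7.** *For each $m\ge1$ there is a constant $K_m$ with the following property. If $\|\varphi\|_2\le m$ and $T\le T_0(\varphi,m)$, then $1-R$ is invertible on $X([0,T])$ and $\|(1-R)^{-1}\|\le K_m$.*

It is essential that $K_m$ depends only on $m$.

*Proof.* Write $|A|_0=\limsup_{T\to0}\|A\|_{X([0,T])\to X([0,T])}$. This is a submultiplicative seminorm. We shall prove
$$
|R^n|_0\le2|\mathcal E|\,(Cm^2)^n/n!\,. \tag{6}
$$
This suffices. Choose $n=n(m)$ so that the right side is at most $1/4$. For small $T$ we then have $\|R^n\|\le\frac12$ and $\|R\|\lesssim m^2$, and $(1-R)^{-1}=(1-R^n)^{-1}\sum_{k<n}R^k$.

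*Step 1: the principal part.* If $A$ is bounded on $L^2$, then $|\mathcal GA|_0=0$. So, up to terms of seminorm zero, $R=\sum_eR_e[\beta_e]$, where
$$
R_e[\beta]w=\mathcal G(\beta(x)\partial_xw),\qquad\beta_e(x)g=\varphi(x,\cdot)\Big(\kappa_e*\big(\bar\varphi(x,\cdot)g+\varphi(x,\cdot)\bar g\big)\Big).
$$
We have $\beta_e(x)g=\beta_e^1(x)g+\beta_e^2(x)\bar g$, with $\beta^i_e(x)$ Hilbert–Schmidt on $H$. Also $\|\beta_e(x)\|\lesssim\|\varphi(x)\|_H^2$.

*Step 2: local smoothing.* Let $\beta$ be any smooth family of bounded real-linear operators on $H$, supported in a compact interval $J$. We claim that
$$
|R_e[\beta]|_0\lesssim|J|\sup_x\|\beta(x)\|. \tag{7}
$$
Take a real $\chi\in C_c^\infty$ equal to 1 near $J$, with $\|\chi\|_2^2\le2|J|$. Let $\zeta=\chi(x)h(y)$, where $h\in\mathcal S$ and $\|h\|_2=1$. Then $b_e(w,\zeta)=[\chi w]$, and $\|\zeta\|_X\le2|J|^{1/2}$ for small $T$. Lemmas 5 and 6 give, for $w\in\mathcal D$ and $\tilde w\in\mathcal T$,
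$$
\|[\chi w]\|_{L^2_t}\lesssim|J|^{1/2}\|w\|_X,\qquad\|[\chi\tilde w]\|_{L^2_t}\lesssim|J|^{1/2}.
$$
Moreover,
$$
\langle\beta\partial_xw,\tilde w\rangle=\langle\partial_x(\beta\chi w),\chi\tilde w\rangle-\langle(\partial_x\beta)w,\tilde w\rangle,
\qquad
[\beta\chi w]\le\sup\|\beta\|\,[\chi w]+C_\beta\|w\|_2 .
$$
Apply Lemma 3 and integrate in time. The terms with constants depending on $\beta$ vanish as $T\to0$, which proves (7).

*Step 3: discretization.* Let $(\chi_j)$ be a smooth nonnegative partition of unity with $\operatorname{supp}\chi_j\subset[(j-1)r,(j+1)r]$. Let $\Pi$ be the Fourier projection on $H$ to $|\eta|\le M$. Put
$$\beta_{e,j}=\Pi\beta_e(jr)\Pi,\qquad R_{e,j}=R_e[\chi_j\beta_{e,j}],\qquad\tilde R=\sum_{e,j}R_{e,j}.$$
The operators $\beta_e(x)$ are compact and depend continuously on $x$. Hence $\sum_j\chi_j\beta_{e,j}\to\beta_e$ uniformly in operator norm as $r\to0$ and $M\to\infty$. By (7), $|R-\tilde R|_0\to0$.

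Again by (7), $|R_{e,j}|_0\le p_{e,j}:=Cr\|\varphi(jr)\|_H^2$. For small $r$,
$$
\sum_jp_{e,j}\le Cm^2,\qquad\max_jp_{e,j}\le C_\varphi r. \tag{8}
$$
In Steps 4 and 5, constants may depend on $\varphi,r,M$, but not on $T\le1$.

*Step 4: $|R_{e,j}R_{e',k}|_0=0$ if $e\ne e'$.* The function $v=R_{e',k}w$ has Fourier support in a strip. The projection $\Pi$ of the frame $e$ restricts it to a nonparallel strip. The intersection is bounded, so $\|\partial_x\Pi v\|_{L^\infty L^2}\lesssim\|w\|_X$. Hence $\|R_{e,j}v\|_X\lesssim T\|w\|_X$.

*Step 5: $|R_{e,j}R_{e,k}R_{e,l}|_0=0$ if $j,l\le k-3$ or $j,l\ge k+3$.* Drop the index $e$. Let $F=\chi_l\beta_l\partial_xw$, so that $\|F\|_{L^2_tH^{-1}_xL^2_y}\lesssim T^{1/2}\|w\|_X$. It suffices to prove, on $[0,T]$,
$$
\|\chi_j\partial_x\mathcal G\chi_k\beta_k\partial_x\mathcal GF\|_{L^2_{t,x,y}}\lesssim\|F\|_{L^2_tH^{-1}_xL^2_y}, \tag{9}
$$
since the triple product then has norm $O(T)$.

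Extend $F$ by zero. Take the Fourier transform in $y$ and the Laplace transform in $t$, on a line $\operatorname{Re}p=\lambda$ with $\lambda\gg1+M^2$ fixed. Then $\partial_x\mathcal G$ has kernel a constant times
$$
\operatorname{sgn}(x-x')e^{-\mu|x-x'|},\qquad\mu^2=\frac{p+ia'\eta^2}{ia},\quad\operatorname{Re}\mu>0 .
$$
We treat $\beta_k^1$ and $\beta_k^2$ separately. In the second case the inner operator is the conjugate of $\partial_x\mathcal G$, acting on $\bar F$. Choose a cutoff $\tilde\chi_l$ equal to 1 on $\operatorname{supp}\chi_l$ and supported on the same side of $\operatorname{supp}\chi_k$. The composite kernel is a constant times
$$
\chi_j(x)\tilde\chi_l(x'')\,\hat\beta_k^i(\eta,\eta')\int\chi_k(x')e^{-\mu|x'-x|-\nu|x'-x''|}\,dx'. \tag{10}
$$
Here $|\eta|,|\eta'|\le M$, $\operatorname{Re}\nu>0$, and $\nu^2=(\pm p+ia'\eta'^2)/(ia)$, with the plus sign for $i=1$.

We have $|\mu|\sim|\nu|\sim|p|^{1/2}$, and also $|\mu+\nu|\gtrsim|p|^{1/2}$. For the plus sign this holds because $\mu$ and $\nu$ lie in the same quadrant. For the minus sign it follows from $|\mu^2-\nu^2|\sim|p|$.

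The points $x$ and $x''$ lie on the same side of $x'$. One integration by parts in $x'$ therefore gains $(\mu+\nu)^{-1}$. So (10) and its $x''$-derivative are bounded by $C|\hat\beta^i_k(\eta,\eta')|$, and they have fixed compact support in $(x,x'')$. The operator thus maps $H^{-1}_xL^2_y$ to $L^2$ uniformly in $p$. Plancherel in $t$ gives (9).

*Step 6: counting.* Expand $\tilde R^n$ into words in the $R_{e,j}$. By Step 4, only words in a single frame contribute. By (8), words in which two consecutive indices differ by at most 2 contribute $O_{n,\varphi}(r)$ in total.

By Step 5, any other contributing word has strictly monotone indices. These words contribute at most $2(\sum_jp_{e,j})^n/n!$ per frame. Letting $r\to0$ and $M\to\infty$ proves (6). ∎

## 5. Proof of Theorem 1

The class (1) is invariant under time reversal, so we work forward in time.

**Part 1.** Fix $u_*\in L^2$ and set $m=\|u_*\|_2+1$. Let $\varepsilon=\varepsilon(m)$ be small, and choose $\varphi\in C_c^\infty$ with $\|u_*-\varphi\|_2<\varepsilon^2$. For $\|u_0-u_*\|_2<\varepsilon^2$, write $u=\varphi+w$. For small $T$, Duhamel's formula is equivalent to
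$$
w=(1-R)^{-1}\big(g+Q(w)\big),\qquad g=U(t)u_0-\varphi+\mathcal N(\varphi,\varphi,\varphi),
$$
where $Q$ collects the terms that are quadratic or cubic in $w$.

For small $T$ we have $\|g\|_X\le2\varepsilon^2+C_\varphi T\le3\varepsilon^2$ and $\|\varphi\|_X\le2m$. By (5), $Q$ has Lipschitz constant $O(m\varepsilon)$ on the ball $\|w\|_X\le\varepsilon$. By Proposition 7, the map is a contraction of that ball if $K_mm\varepsilon\ll1$. The implicit function theorem gives analytic dependence on $u_0$.

Any solution with datum $u_0$ satisfies $\|u-\varphi\|_{X([0,T'])}<\varepsilon$ for small $T'$. It therefore agrees with the fixed point on $[0,T']$, and a connectedness argument gives uniqueness.

The existence time is uniform near each $u_*$, and hence on compact subsets of $L^2$. Composing finitely many local solution maps gives the statement on compact subintervals.

**Part 2.** Choose $t_0$ so that $B_{[t_0,T_+)}(u,u)$ is small. By (5), $\|u\|_{X([t_0,t])}\le2\|u(t_0)\|_2$ for all $t<T_+$. For $t_0\le s<t<T_+$, (5) then gives
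$$\|U(-t)u(t)-U(-s)u(s)\|_2\lesssim B_{[s,t]}(u,u)\,\|u(t_0)\|_2 .$$
So $U(-t)u(t)$ converges as $t\to T_+$. If $T_+$ were finite, the locally uniform existence time would extend $u$ past $T_+$.

**Part 3.** For small data, (5) gives a contraction on the ball $\|u\|_{X(I)}\le2\|u_0\|_2$, for every $I\ni0$. By Lemma 5, $B_{\mathbb R}(u,u)\lesssim\|u_0\|_2^2$, and Part 2 applies.

**Part 4.** If $u_0\in H^k$, then $z\mapsto u_0(\cdot+z)$ is $C^k$ into $L^2$. The solution map is analytic and commutes with translations. So $z\mapsto u(\cdot,\cdot+z)$ is $C^k$ into $C(I;L^2)$, which means $u\in C(I;H^k)$. The chain rule gives continuous dependence in $H^k$.

Finally, let $v\in L^\infty(I;H^1)$ be a distributional solution. In each frame,
$$\|v\,\partial_x(\kappa_e*_y|v|^2)\|_2\lesssim\|v\|_{L^\infty_xL^2_y}^2\|\partial_xv\|_2\lesssim\|v\|_{H^1}^3 .$$
Thus $\mathcal Lv\in L^\infty_tL^2$, and $v\in X(I)$. By (2) and Lemma 5, its classical nonlinearity agrees with the extended one. Uniqueness in $X$ applies. ∎

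## 6. Proof of Theorem 2

Now $L=\Delta$, and the frames are $(x,y)$ and $(y,x)$. We use the Marchenko formula for DS-I (compare [NP, FS]) and prove every property that we need. The algebra in Lemma 8 follows Pöppe's operator method [P].

Identify $F\in L^2(\mathbb R^2)$ with the operator whose kernel is $F(x,y)$. Let
$$\Omega=\{F\in L^2:1+\sigma F^*F>0\},$$
which is an open set. Let $P_x$ be multiplication by $1_{(-\infty,x)}$, and put
$$f(x)=F(x,\cdot),\qquad C_x=F^*P_xF=\int_{-\infty}^x\bar f(s)\otimes f(s)\,ds.$$
For a self-adjoint Hilbert–Schmidt operator $C$ with $1+\sigma C>0$, define
$$
(\Theta(C)g)(y)=\sigma\int_{-\infty}^yg(r)\,\big((1+\sigma P_yCP_y)^{-1}P_yC(\cdot,y)\big)(r)\,dr .
$$
Let $\Lambda\ge1$, and consider the set of $C$ with
$$
\|C\|_{HS}\le\Lambda,\qquad1+\sigma C\ge\Lambda^{-1}. \tag{11}
$$
On this set $\|(1+\sigma P_yCP_y)^{-1}\|\le\Lambda$. By the resolvent identity, $\Theta$ is bounded and Lipschitz there in Hilbert–Schmidt norm.

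Since $\Theta(C)$ is a Volterra operator, iterated Cauchy–Schwarz gives $\|\Theta^n\|\le\|\Theta\|_{HS}^n/\sqrt{n!}$. So $(1-\Theta(C))^{-1}$ is also bounded and Lipschitz on (11), in operator norm.

Define the continuous map $\mathcal I:\Omega\to L^2$ by
$$
(\mathcal IF)(x,\cdot)=(1-\Theta(C_x))f(x). \tag{12}
$$

**Lemma 8.** *If $F_0\in\Omega\cap\mathcal S$, then $q(t)=\mathcal I(e^{it\Delta}F_0)$ belongs to $C^\infty(\mathbb R;\mathcal S)$ and solves (DS-I). For all $F\in\Omega$,*
$$
\sigma\|\mathcal IF\|_2^2=\log\det(1+\sigma F^*F). \tag{13}
$$

*Proof.* The flow $F=e^{it\Delta}F_0$ multiplies the operator $F_0$ on both sides by unitaries, so it preserves $\Omega$. Let $A=A(t,x,y)$ be the operator on $L^2(-\infty,0)$ with kernel $F(t,x+s,y+r)$. Set
$$D=\sigma A^*,\quad Y=(1+AD)^{-1},\quad Z=(1+DA)^{-1},\quad W=YA=AZ .$$
For smooth kernels, write $\{K\}=K(0,0)$, and let $K\diamond K'$ have kernel $K(s,0)K'(0,r)$. Then $\{K\diamond K'\}=\{K\}\{K'\}$.

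Since $W=A-AZDA$, formula (12) says that
$$
q=\{W\}=F(t,x,y)-A(0,\cdot)\,ZD\,A(\cdot,0). \tag{14}
$$
The $L^2$ norms of $A(0,\cdot)$ and $A(\cdot,0)$ decay rapidly in $x$ and in $y$ respectively, as do those of their derivatives. All derivatives of $ZD$ are bounded operators, uniformly in $(x,y)$. Hence $q\in C^\infty(\mathbb R;\mathcal S)$.

In the rest of this proof, subscripts denote derivatives. Every first derivative satisfies $W'=YA'Z-WD'W$. Differentiating again,
$$
\begin{aligned}
W_{xx}&=YA_{xx}Z-WD_{xx}W+2(YA_xZ_x-WD_xW_x),\\
W_{yy}&=YA_{yy}Z-WD_{yy}W+2(Y_yA_yZ-W_yD_yW).
\end{aligned}
$$
Since $iA_t=-\Delta A$ and $iD_t=\Delta D$, we obtain
$$
iW_t+\Delta W=2\big(YA_xZ_x-W(D_xW)_x\big)+2\big(Y_yA_yZ-(WD_y)_yW\big). \tag{15}
$$
The fundamental theorem of calculus gives
$$(DA)_x=D\diamond A,\quad(D_xA)_x=D_x\diamond A,\quad(AD)_y=A\diamond D,\quad(AD_y)_y=A\diamond D_y .$$
It follows that
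$$
\begin{aligned}
Z_x&=-ZD\diamond W,&(D_xW)_x&=(D_x-D_xWD)\diamond W,\\
Y_y&=-W\diamond DY,&(WD_y)_y&=W\diamond(D_y-DWD_y).
\end{aligned}
$$
Substituting into (15),
$$
iW_t+\Delta W=-2(WD)_x\diamond W-2W\diamond(DW)_y. \tag{16}
$$
Now $WD=1-Y$, $DW=1-Z$ and $DY=ZD=\sigma W^*$. Therefore
$$\{WD\}_y=\{DW\}_x=\sigma|q|^2 .$$
Also $\{WD\}\to0$ as $y\to-\infty$, and $\{DW\}\to0$ as $x\to-\infty$. Applying $\{\cdot\}$ to (16) gives (DS-I).

Finally,
$$\partial_x\log\det(1+DA)=\operatorname{Tr}(ZD\diamond A)=\{WD\},$$
so $\partial_x\partial_y\log\det(1+DA)=\sigma|q|^2$. The determinant tends to 1 as $x$ or $y$ tends to $-\infty$, and to $\det(1+\sigma F^*F)$ as both tend to $+\infty$. Integrating gives (13) for Schwartz $F$, and continuity gives it on $\Omega$. ∎

Writing (13) in terms of singular values shows, for either sign $\sigma$, that
$$
\|F\|_2^2\le\Lambda,\qquad1+\sigma F^*F\ge\Lambda^{-1},\qquad\text{where }\Lambda=\exp\|\mathcal IF\|_2^2 . \tag{17}
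$$
In particular, every $C_x$ satisfies (11) with this $\Lambda$.

**Lemma 9.** *The map $\mathcal I:\Omega\to L^2$ is onto.*

*Proof.* Given $q\in L^2$, consider the following differential equation for self-adjoint Hilbert–Schmidt operators:
$$
\frac{dC}{dx}=\bar f\otimes f,\qquad f(x)=(1-\Theta(C(x)))^{-1}q(x),\qquad C(-\infty)=0 .
$$
On each set (11), the right side is bounded and Lipschitz in $C$, with constants $O_\Lambda(\|q(x)\|_H^2)$. These are integrable in $x$, so the equation is locally solvable from $-\infty$.

Suppose the solution exists up to $x_0$. The function $F(x,\cdot)=1_{x<x_0}f(x)$ lies in $\Omega$, and $\mathcal IF=1_{x<x_0}q$. By (17), $C(x_0)$ satisfies (11) with $\Lambda=\exp\|q\|_2^2$, independently of $x_0$. So the solution extends to $+\infty$ and yields $F\in\Omega$ with $\mathcal IF=q$. ∎

**Lemma 10.** *The solutions in Lemma 8 satisfy $B_{\mathbb R}(q,q)\le C(\|q(0)\|_2)$, with $C$ increasing.*

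*Proof.* The singular values of $F(t)$ are constant, so (17) holds for all $t$ with $\Lambda=\exp\|q(0)\|_2^2$. By (14),
$$|q(t,x,y)|\lesssim_\Lambda|F(t,x,y)|+\|F(t,x,\cdot)\|_2\,\|F(t,\cdot,y)\|_2 .$$
Hence $\|q\|_{L^4_{t,x,y}}\lesssim_\Lambda\|F\|_S+\|F\|_S^2\lesssim_\Lambda1$.

By (12), as operators on $H$,
$$q(x)\otimes\bar q(x)=(1-\Theta(C_x))\,\big(f(x)\otimes\bar f(x)\big)\,(1-\Theta(C_x))^* .$$
The Lipschitz bound for $\Theta$ gives
$$\|\Theta(C_{x+h})-\Theta(C_x)\|\lesssim_\Lambda\Big|\int_x^{x+h}\|f(s)\|_H^2\,ds\Big| .$$
By Hardy's inequality, in the frame $e=(x,y)$,
$$b_e(q,q)\lesssim_\Lambda b_e(F,F)+\|F\|_{L^4_xL^2_y}^4 .$$
The right side has $L^2_t(\mathbb R)$ norm $O_\Lambda(1)$, by Lemma 5 and the $L^8_tL^4_x$ Strichartz estimate.

Transposing $F$ transposes $W$ and exchanges the variables of $q$. So the same bound holds in the other frame. ∎

*Proof of Theorem 2.* Let $u_0\in L^2$, with maximal solution $u$. By Lemma 9, $u_0=\mathcal IF_0$ for some $F_0\in\Omega$. Choose $F_n\in\Omega\cap\mathcal S$ converging to $F_0$.

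The solutions $q_n=\mathcal I(e^{it\Delta}F_n)$ satisfy $q_n(0)\to u_0$. By Theorem 1(1), $q_n\to u$ in $X(I)$ for every compact $I\subset(T_-,T_+)$. Lemmas 5 and 10 give
$$B_I(u,u)\le C(\|u_0\|_2+1),$$
uniformly in $I$. By Theorem 1(2), $u$ is global and scatters in both directions. ∎

## References

[C] H. Chihara, *The initial value problem for the elliptic-hyperbolic Davey–Stewartson equation*, J. Math. Kyoto Univ. 39 (1999), 41–66.

[CKS] J. Colliander, C. Kenig, G. Staffilani, *On solutions for the Kadomtsev–Petviashvili I equation*, arXiv preprint (2001).

[FS] A. S. Fokas, L.-Y. Sung, *On the solvability of the N-wave, Davey–Stewartson and Kadomtsev–Petviashvili equations*, Inverse Problems 8 (1992).

[GS] J.-M. Ghidaglia, J.-C. Saut, *On the initial value problem for the Davey–Stewartson systems*, Nonlinearity 3 (1990), 475–506.

[Ha] S. Hadama, *Small-data $L^2$ theory for the intermediate NLS and the Calogero–Moser derivative NLS*, arXiv:2608.01138.

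[H1] N. Hayashi, *Local existence in time of small solutions to the Davey–Stewartson systems*, Ann. Inst. H. Poincaré Phys. Théor. 65 (1996), 313–366.

[H2] N. Hayashi, *Local existence in time of solutions to the elliptic-hyperbolic Davey–Stewartson system without smallness condition on the data*, J. Anal. Math. 73 (1997).

[HH1] N. Hayashi, H. Hirata, *Global existence and asymptotic behaviour in time of small solutions to the elliptic-hyperbolic Davey–Stewartson system*, Nonlinearity 9 (1996).

[HH2] N. Hayashi, H. Hirata, *Local existence in time of small solutions to the elliptic-hyperbolic Davey–Stewartson system in the usual Sobolev space*, Proc. Edinburgh Math. Soc. 40 (1997).

[HHK] M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

[LP] F. Linares, G. Ponce, *On the Davey–Stewartson systems*, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993), 523–548.

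[NP] L. P. Nizhnik, M. D. Pochinaiko, *Integration of the nonlinear two-dimensional spatial Schrödinger equation by the inverse-problem method*, Funct. Anal. Appl. 16 (1982).

[NRT] A. Nachman, I. Regev, D. Tataru, *A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey–Stewartson equation and to the inverse boundary value problem of Calderón*, Invent. Math. 220 (2020).

[OT] T. Ozawa, Y. Tsutsumi, *Space-time estimates for null gauge forms and nonlinear Schrödinger equations*, Differential Integral Equations 11 (1998).

[P] C. Pöppe, *Construction of solutions of the sine-Gordon equation by means of Fredholm determinants*, Physica D 9 (1983).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
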